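# Almost endomorphisms in the rank metric and the tame–wild dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $\Lambda$ a finite dimensional algebra over an algebraically closed field, we ask whether a linear map that commutes with a representation of $\Lambda$ up to errors of small rank is close to an endomorphism of a nearby representation. Equivalently, we ask whether $\Lambda[t]$ is rank-stable. We prove that this holds if and only if $\Lambda$ is tame. As applications, we determine the finite groups $G$ for which $G\times\mathbb Z$ is rank-stable, in every characteristic, and we classify the rank-stable right-angled Artin groups.

## 1. Introduction

This paper connects the stability theory of matrix equations with the representation theory of finite dimensional algebras. The first subject asks when approximate solutions lie near exact ones. The second divides algebras into tame ones, whose indecomposable modules occur in one-parameter families, and wild ones. Our goal is to show that, for the equations defining an endomorphism of a module, these two dividing lines coincide.

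The introduction is arranged as follows:

- Section 1.1 describes the stability problem and states Theorem A.
- Section 1.2 explains the role of representation type in the proof.
- Section 1.3 describes the consequences for groups, including Theorem B.
- Section 1.4 lists the contents of the later sections.

Throughout, $k$ is an algebraically closed field of any characteristic, and algebras of finite representation type count as tame.

### 1.1. Motivation from matrix equations

A finitely presented $k$-algebra is *rank-stable* if for every $\varepsilon>0$ there is $\delta>0$ with the following property. Whenever $n\times n$ matrices satisfy the defining relations up to errors of rank at most $\delta n$, there is an exact solution, possibly of another size, which after padding with zeros differs from them by matrices of rank at most $\varepsilon n$.

This notion is due to Elek–Grabowski [EG] for groups and to Bauer–Blachar–Greenfeld [BBG] for algebras. The latter show that it is independent of the presentation, and that a group is rank-stable exactly when its group algebra is. They also prove that finite dimensional algebras are rank-stable, and that stability passes to free products, direct products and matrix rings.

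Commutation relations are not covered by these constructions. Elek–Grabowski treat almost commuting unitary or self-adjoint matrices, and the case of arbitrary matrices is recorded as open in [EG, Remark 2] and [BBG, §1]. Bachner [Ba] studies the related question of uniqueness of approximate representations of amenable algebras.

We address the general problem of adjoining one commuting operator to an arbitrary finite dimensional algebra, and obtain a complete answer.

**Theorem A** (4.1, 5.1). *For a finite dimensional $k$-algebra $\Lambda$, the following are equivalent:*

1. *$\Lambda$ is tame;*
2. *$\Lambda[t]$ is rank-stable;*
3. *$\Lambda[t^{\pm1}]$ is rank-stable.*

For example, almost endomorphisms of representations of a connected acyclic quiver can always be corrected precisely when the quiver is Dynkin or extended Dynkin. The proof uses ultraproducts and gives no explicit dependence of $\delta$ on $\varepsilon$.

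### 1.2. Motivation from representation theory

Elek [El] conjectured that a finite dimensional algebra is tame exactly when its modules are *hyperfinite*, meaning that each has a submodule of small codimension which is a sum of modules of bounded dimension. He proved hyperfiniteness for string algebras, and Eckert [Ec] did so for tame hereditary, tame concealed and clannish algebras. We need it for all tame algebras, and prove it in Section 3.

Hyperfiniteness does not directly give stability. Cutting a module into bounded pieces ignores the almost endomorphism $t$, and creates errors much larger than the original ones. We must therefore choose the pieces compatibly with $t$.

After removing the eigenvalues of $t$ of large multiplicity, the limit object is linear over a field of rational functions in $t$. The obstacle to a compatible choice is that $t$ may be algebraically related to the parameter of a family of $\Lambda$-modules. Crawley-Boevey's theorem on homogeneous tubes shows that every such relation comes from a direct summand of finite rank over this field, which can be corrected separately. On the complement, $t$ behaves like a generic scalar, and a tiling lemma supplies the pieces.

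For the converse, we construct expanding modules with an almost endomorphism and transport them along a representation embedding. Expanders were used by Eckert [Ec] to obstruct hyperfiniteness, and by Ioana [Io] to obstruct stability of product groups in permutations.

### 1.3. Motivation from group theory

For a finite simple graph $\Gamma$, the right-angled Artin group $A_\Gamma$ is generated by the vertices, with adjacent vertices commuting.

**Theorem B** (6.2). *The group $A_\Gamma$ is rank-stable over $k$ if and only if every vertex of $\Gamma$ has degree at most one.*

This contains the case of free abelian groups raised in [EG]. It also shows that $F_2\times\mathbb Z$ is unstable, as Ioana [Io] proved for permutations. In Corollary 6.1 we find that stability of $G\times\mathbb Z$, for $G$ finite, depends on the characteristic of $k$.

### 1.4. Summary of results

In Section 2, we set up the limit category and prove the tiling lemma. In Section 3, we prove hyperfiniteness for tame algebras. In Sections 4 and 5, we prove the two directions of Theorem A. In Section 6, we give the applications to groups.

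## 2. Preliminaries

### 2.1. The limit category

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$ and integers $n_i\to\infty$. Let $K$ be the ultrapower of $k$, an algebraically closed field. We use the rank ultraproducts of [AP, El] in the following form.

The objects of the category $\mathcal C$ are sequences $V=(V_i)$ of $k$-vector spaces with $\dim V_i=O(n_i)$. Morphisms are sequences $f=(f_i)$ of linear maps, modulo those with $|f|=0$, where
$$|V|=\lim_\omega\frac{\dim V_i}{n_i},\qquad |f|=\lim_\omega\frac{\operatorname{rk}f_i}{n_i}.$$
This category is $K$-linear and abelian, with kernels and cokernels computed termwise. Every short exact sequence splits. The dimension $|V|$ is additive and determines $V$ up to isomorphism.

The usual diagonal argument gives two further properties:

- Morphism spaces are complete for $|f-g|$. Hence monotone sequences of subobjects have suprema and infima, whose dimensions are the limits of the dimensions.
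- A finite system of equations in unknown morphisms that is solvable with arbitrarily small errors is solvable exactly.

For a $K$-algebra $R$, an *$R$-object* is an object $V$ with a $K$-algebra map $R\to\operatorname{End}(V)$. For a $k$-algebra $A$, an $A$-object means an $A_K$-object, where subscripts denote extension of scalars.

For a finitely presented $R$-module $Z$, we define $\operatorname{Hom}_R(Z,V)\in\mathcal C$ as the kernel of a presentation matrix acting on copies of $V$. Tensor products are defined by cokernels in the same way. In particular, if $R$ is finite dimensional over a field $F\supset K$, then every coherent (that is, finitely presented) functor $\Phi$ on $R$-modules can be evaluated on $V$.

This evaluation is exact in $\Phi$. Indeed, a sequence of coherent functors that is exact on finite dimensional modules is exact on all modules, and
$$\operatorname{Hom}_{\mathcal C}(U,\Phi V)=\Phi\operatorname{Hom}_{\mathcal C}(U,V)\qquad\text{for all }U\in\mathcal C.$$

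### 2.2. Stability in the limit category

Let $A$ be a finitely presented $k$-algebra with fixed generators.

- An $A$-object is *liftable* if it is isomorphic to a sequence of $A$-modules.
- It is *$\varepsilon$-close* to an $A$-object $W$ if it receives a morphism $f$ from $W$ in $\mathcal C$ such that $|\ker f|$, $|\operatorname{coker}f|$ and $|fa-af|$ are at most $\varepsilon$ for each generator $a$.
- It is *approximable* if, for every $\varepsilon>0$, it is $\varepsilon$-close to a liftable object.

Finite direct sums of approximable objects are approximable. So is any object that is arbitrarily close to approximable ones.

**Lemma 2.1.** *If $A$ is rank-stable, then every $A$-object is liftable. If every $A$-object is approximable, for every choice of $(n_i)$, then $A$ is rank-stable.*

*Proof.* For the first claim, apply the definition termwise. The change of dimension is negligible by [BBG, Lemma 3.2].

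For the second, a sequence of counterexamples for a fixed $\varepsilon$, with $\delta\to0$, has sizes $n_i\to\infty$ and defines an $A$-object. Suppose it is $\varepsilon'$-close to a liftable object by way of $f$. After a change of rank $O(\varepsilon'n_i)$ and a choice of basis in the source, $f_i$ is a coordinate inclusion or projection. The padded matrices then differ by rank $O(\varepsilon'n_i)$, a contradiction for small $\varepsilon'$. ∎

By [BBG, §5], every object over a finite dimensional $k$-algebra is therefore liftable.

**Lemma 2.2.** *A $K[t]$-object has a decomposition $V=V_{\rm tor}\oplus V_{\rm div}$, preserved by all endomorphisms commuting with $t$. Here $V_{\rm div}$ is a $K(t)$-object, and $V_{\rm tor}$ is the supremum of an increasing sequence of kernels $\ker p_j(t)$, with $p_j\ne0$.*

*Proof.* Choose $p_j\mid p_{j+1}$ such that $|\ker p_j(t)|$ tends to $\sup_{p\neq0}|\ker p(t)|$. Put $V_{\rm tor}=\sup\ker p_j(t)$ and $V_{\rm div}=\inf\operatorname{im}p_j(t)$. These are preserved by the commutant of $t$, and their dimensions add up to $|V|$.

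For $p\neq0$,
$$|\ker p(t)\cap\operatorname{im}p_j(t)|=|\ker (pp_j)(t)|-|\ker p_j(t)|\longrightarrow0 .$$
Thus $p(t)$ is injective on $V_{\rm div}$, hence invertible there. It follows that $V_{\rm div}\cap V_{\rm tor}=0$. ∎

### 2.3. Tiling

The next lemma is a one-sided version of the description of noncommutative rank by shrunk subspaces [FR]. Its proof is related to the Wong sequences of [IKQS].

**Lemma 2.3.** *Let $X$ be a finite dimensional $K$-vector space and $X\otimes H\to V$ a morphism in $\mathcal C$. For $Y\subset X$, write $H(Y)$ for the image of $Y\otimes H$. Suppose that $|H(Y)|\ge c\dim Y$ for every subspace $Y$, where $c\geq 0$. Then there is a morphism $U\to H$ with $|U|=c$ such that $X\otimes U\to V$ is a monomorphism.*

*Proof.* First let $X,H,V$ be finite dimensional $k$-vector spaces. A tuple $\Phi=(\phi_1,\dots,\phi_u)\in H^u$ defines a map $X^u\to V$. Let $Y(\Phi)\subset X$ be the span of all components of elements of $\ker\Phi$.

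Call $\Phi$ *general* if its rank is maximal and, subject to this, $\dim Y(\Phi)$ takes its maximal value $y(u)$. General tuples form a dense open set. Maximality of rank implies $\Psi(\ker\Phi)\subset\operatorname{im}\Phi$ for all $\Psi\in H^u$. Taking $\Psi$ with one nonzero component gives
$$H(Y(\Phi))\subset\operatorname{im}\Phi .$$

The function $y(u)$ is nondecreasing and bounded by $\dim X$. Given $u_0$, we can therefore find $u\in[u_0,u_0+\dim X]$ with $y(u)=y(u+1)$. Choose a general $\Phi\in H^u$ such that $(\Phi,\phi)$ is general for a dense set of $\phi\in H$. For these $\phi$ we have $Y(\Phi,\phi)=Y(\Phi)=:Y$.

If $y\in Y$, then $\phi(y)=\Phi(x)$ for some $x\in X^u$. The element $(x,-y)$ lies in $\ker(\Phi,\phi)$, so $x\in Y^u$. By density, $H(Y)=\Phi(Y^u)$. Since $\ker\Phi\subset Y^u$, we obtain
$$\operatorname{rk}\Phi=\dim H(Y)+u\dim(X/Y).$$

Now apply this termwise, with $u_0=\lfloor cn_i\rfloor$. The subspaces so obtained define a subspace $Y\subset X$. The resulting map $X\otimes U\to V$ has rank $|H(Y)|+c\dim(X/Y)\ge c\dim X$. ∎

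We deduce a linear Rokhlin lemma; compare the tilings in [El, Ba].

**Lemma 2.4.** *Let $D$ be a finitely generated field extension of $K$.*

*(a) For a $D$-object $W$ and a nonzero finite dimensional $K$-subspace $Q\subset D$, there is $U\subset W$ such that multiplication $Q\otimes U\to W$ is an isomorphism.*

*(b) Short exact sequences of $D$-objects split, and $D$-objects of equal dimension are isomorphic.*

*Proof.* For (a), apply Lemma 2.3 with $X=Q$, $H=W$ and $c=|W|/\dim Q$. Here $H(Y)=W$ whenever $Y\ne0$.

For (b), let $s_j$ be finitely many generators of the field $D$ over $K$. Polynomials of bounded degree in the $s_j$ provide $Q$ with $\dim(Q+s_jQ)\le(1+\varepsilon)\dim Q$ for all $j$. Write $W=Q\otimes U$. Any morphism $g$ from $U$ to a $D$-object $W'$ extends to $W$ by $qu\mapsto qg(u)$. This extension commutes with the $s_j$ up to rank $\varepsilon|W|$.

Lifting $U$ along an epimorphism $W'\to W$ thus gives an approximately $D$-linear section. If $|W'|=|W|$, applying (a) to $W'$ as well gives an approximately $D$-linear isomorphism. The diagonal argument makes both exact. ∎

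From now on $F=K(t)$, and $Q_m$ denotes the polynomials of degree less than $m$. There are $F$-objects of every dimension, obtained by letting $t$ act termwise as a single Jordan block.

### 2.4. Tame and wild algebras

For a $\Lambda$-$k[s]$-bimodule $R$, free of finite rank over $k[s]$, put
$$R_\lambda[j]=R\otimes_{k[s]}k[s]/(s-\lambda)^j .$$

**Theorem 2.5** (Crawley-Boevey [CB1, CB2]). *Let $\Lambda$ be tame and $\ell\ge1$. There are finitely many such bimodules $R$ for which all but finitely many indecomposable modules of dimension at most $\ell$ have the form $R_\lambda[j]$. For each $R$, all but finitely many $\lambda$, and all $j\ge1$, the natural sequence*
$$0\to R_\lambda[j]\to R_\lambda[j-1]\oplus R_\lambda[j+1]\to R_\lambda[j]\to0\tag{2.1}$$
*is almost split.*

The bimodules in [CB2] are defined over localizations of $k[s]$, and we have chosen $\Lambda$-stable lattices in them. For fixed dimensions, the assertions are first order statements over $k$. They therefore hold over every algebraically closed extension of $k$, with the same bimodules, exceptional modules and exceptional parameters.

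**Theorem 2.6** (Drozd [Dr2]). *If $\Lambda$ is not tame, then it is wild. In particular, for every finite dimensional algebra $\Theta$ there is a $\Lambda$-$\Theta$-bimodule $B$, finitely generated and projective over $\Theta$, such that $B\otimes_\Theta-$ preserves indecomposability and non-isomorphism of finite dimensional modules.*

## 3. Hyperfiniteness of modules over tame algebras

### 3.1. Overview of Section 3

In this section we prove the following implication of Elek's conjecture.

**Theorem 3.1.** *Let $\Lambda$ be tame and $\varepsilon>0$. There is $L$ such that every finite dimensional module $M$ has a submodule of codimension at most $\varepsilon\dim M$ which is a direct sum of modules of dimension at most $L$.*

In Section 3.2 we recall Belitskii's algorithm [Be], in the setting of [Se], and record the graph structure of its output. The role of links between pieces appears in [XZ]. In Section 3.3 we use this structure to find small separators, and iterate as in [LT].

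By Morita equivalence, we may assume that $\Lambda$ is basic. Since $\Lambda^{\rm op}$ is also tame, duality allows us to prove the theorem with quotients in place of submodules.

### 3.2. Belitskii's algorithm

Let $\mathfrak r$ be the radical of $\Lambda$, and let $e_a$ be a complete set of primitive orthogonal idempotents. Choose a basis $\beta_1,\beta_2,\dots$ of $\mathfrak r$, with each element in some $e_a\Lambda e_b$, adapted to the powers of $\mathfrak r$ so that higher powers come later. We work over an algebraically closed field $\Omega\supset k$.

A *presentation* is a map $d:P_1\to\mathfrak rP_0$, where $P_0,P_1$ are written as direct sums of modules $\Lambda_\Omega e_a$. The summands of $P_0$ are *rows*, those of $P_1$ are *columns*, and together they are the *vertices*. Write $d=\sum\beta_lD_l$ with scalar matrices $D_l$. Each nonzero entry of a $D_l$ is an *edge* between a row and a column.

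A *stage* consists of the following data:

- partitions of the rows and of the columns into ordered *strips*, each made of isomorphic projectives;
- an equivalence relation on strips, with compatible bijections between equivalent strips;
- a downward closed set of *finished* blocks.

Here a block $(l,\rho,\gamma)$ is the part of $D_l$ in row strip $\rho$ and column strip $\gamma$. We put $(l,\rho,\gamma)\le(l',\rho',\gamma')$ if $l<l'$, or if $l=l'$, $\rho\ge\rho'$ and $\gamma\le\gamma'$.

Let $N$ be the space of maps supported on unfinished blocks. We require two properties.

(i) Each finished block of $d$ is zero, or a scalar multiple of the identity between equivalent strips.

(ii) The set
$$E=\{g=(g_0,g_1)\in\operatorname{End}P_0\times\operatorname{End}P_1:\ g_0d'-d''g_1\in N\}$$
is independent of $d',d''\in d+N$. Modulo $\mathfrak r$, its elements are block upper triangular, with equal diagonal blocks on equivalent strips.

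Initially the strips are the isotypic components, distinct strips are inequivalent, and nothing is finished.

At any stage, triangularity makes $N$ stable under multiplication by $E$, so $E$ is an algebra by the Leibniz rule. By (i), it contains the algebra $E_0$ of all block diagonal matrices over $\Omega$ with equal blocks on equivalent strips. Hence $E=E_0\oplus J$, where $J$ is the nilpotent ideal of elements whose diagonal blocks vanish modulo $\mathfrak r$.

Choose a minimal unfinished block $(l,\rho,\gamma)$, with value $D$, and let $N'$ be spanned by the other unfinished blocks. Then $JN+NJ\subset N'$. The formula $\partial h=h_0d-dh_1\bmod N'$ defines a map of $E_0$-bimodules $\partial:J\to N/N'$, which depends only on the finished blocks. Its target is simple, so $\partial$ is surjective or zero.

Suppose that $d',d''\in d+N$ have values $D',D''$ in the chosen block. If $g\in E$ has diagonal blocks $g_\rho,g_\gamma$ and component $h\in J$, then
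$$g_0d'-d''g_1\equiv g_\rho D'-D''g_\gamma+\partial h\pmod{N'}.\tag{3.1}$$
We finish the block in one of three ways.

- **Regularization.** If $\partial$ is surjective, a base change $1+h$ makes $D=0$.
- **Edge step.** If $\partial=0$ and $\rho,\gamma$ are inequivalent, use $E_0$ to bring $D$ to the form $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Subdivide the strips accordingly, and declare the substrips joined by the identity block equivalent.
- **Loop step.** If $\partial=0$ and $\rho,\gamma$ are equivalent, use $E_0$ to bring $D$ to Weyr form. This is Jordan form, reordered so that its commutant is block upper triangular. Substrips are indexed by an eigenvalue, a Jordan block size and a position in the block. Those with the same eigenvalue and size become equivalent.

Equivalent strips are always subdivided in the same way. Equation (3.1) shows that (i) and (ii) persist. No step changes a finished entry.

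The bijections between equivalent strips partition the vertices into *pieces*, and pieces only merge as the algorithm proceeds. Edges arise in two ways:

- A *link* is an entry $1$ from an edge step, or an off-diagonal entry of a Jordan block. Links join previously distinct pieces, either in pairs or along paths. Thus the links form a forest whose components are the pieces.
- A loop step of size $u\times u$ also places one *eigenvalue* inside each of $u$ pieces.

At the end $N=0$ and $E=\operatorname{End}(d)$. The presentation is the direct sum of its final pieces. These are indecomposable, because they correspond to primitive idempotents of $E_0$.

**Lemma 3.2.** *If $\Lambda$ is tame, the entries of each final piece generate a field of transcendence degree at most one over $k$.*

*Proof.* A final piece $P$ is either a single column or a minimal presentation of an indecomposable module. By Theorem 2.5, it is isomorphic to a presentation over an algebraically closed subfield $\Omega_1$ of transcendence degree at most one over $k$.

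Suppose that some entry $\mu$ of $P$ lies outside $\Omega_1$, and choose one that is finished as early as possible. It is an eigenvalue of the block $D$ in a loop step. Choose $\sigma\in\operatorname{Aut}(\Omega/\Omega_1)$ such that $\sigma\mu$ is not an eigenvalue of $D$.

Apply $\sigma$ to the entries of $P$ alone in the final presentation $d$, obtaining $d'$. Then $d'\cong d$, and $d'\in d+N$ for the stage preceding that loop step. By (ii) and (3.1), the corresponding block $D'$ is conjugate to $D$. But $D'$ is triangular with $\sigma\mu$ on its diagonal, a contradiction. ∎

### 3.3. Separators

**Lemma 3.3.** *For $\Lambda$ tame, there is $C$ such that every module $M$ of dimension $n\ge C$ has a quotient $M_1\oplus M_2$ satisfying*
$$m:=\min_j\dim M_j\ge\sqrt n/C,\qquad n-\dim M_1-\dim M_2\le C\sqrt m .$$

*Proof.* By the Nullstellensatz, we may extend scalars to an algebraically closed field $\Omega$ containing algebraically independent elements $\lambda,\mu$ over $k$. Implied constants below depend only on $\Lambda$.

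Run the algorithm on a minimal presentation of $M$. Call a loop step *large* if its pieces have more than $\sqrt n$ vertices. At the first large loop step, if there is one, we intervene as follows.

- If the block has size at least two, change two of its columns so that $\lambda$ and $\mu$ are eigenvalues.
- If it has size one, replace its entry by $\lambda$. At the next large loop step, if there is one, change one column so that $\mu$ is an eigenvalue.

These changes preserve the stage. The final presentation differs from a presentation of $M_\Omega$ by a map whose image has dimension $O(1)$.

*Case 1: $\mu$ was used.* By Lemma 3.2, $\lambda$ and $\mu$ lie in different final pieces. Each of these has more than $\sqrt n$ vertices and is a minimal presentation. In a minimal presentation, the number of columns is at most $\dim\Lambda$ times the number of rows. Thus the final presentation is a sum $d_1\oplus d_2$, in which each $d_j$ has at least a constant multiple of $\sqrt n$ rows.

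*Case 2: $\mu$ was not used.* Replace the entry $\lambda$, if present, by zero. Call the maximal pieces with at most $\sqrt n$ vertices, among those occurring at all stages, *clusters*. They partition the vertices. Every remaining eigenvalue lies inside a cluster, so contracting the clusters gives a forest.

Choose a cluster whose removal leaves components with at most half of the rows each. Set all entries incident to this cluster to zero. This changes the presentation by a map with image of dimension $O(\sqrt n)$. The result can be grouped as $d_1\oplus d_2$, with at least a third of the rows in each summand. There are at least $n/\dim\Lambda$ rows in total.

In either case, let $Z\subset P_0$ be the image of the total change, and let $Z_1,Z_2$ be its projections to the targets of $d_1,d_2$. Let $M_j$ be the quotient of $\operatorname{coker}d_j$ by the image of $Z_j$. Then $M_\Omega$ surjects onto $M_1\oplus M_2$, with kernel of dimension at most $2\dim Z$. Moreover, $\dim M_j$ is at least the number of rows of $d_j$ minus $\dim Z$. The required bounds follow in both cases. ∎

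*Proof (of Theorem 3.1).* Choose $n_0$ with $\varepsilon\sqrt{n_0}\ge2C$, and take $L\ge\max(C,C^2n_0^2)$. We claim that a module of dimension $n\ge n_0$ has a quotient of the required form with kernel of dimension at most $\varepsilon n-2C\sqrt n$. This is clear for $n\le L$.

For $n>L$, apply Lemma 3.3. The dimensions $m_1,m_2$ of the two summands are at least $n_0$, and
$$\sqrt{m_1}+\sqrt{m_2}\ge\sqrt{m_1+m_2}+\tfrac12\sqrt m .$$
By induction, the total kernel has dimension at most $\varepsilon(m_1+m_2)-2C\sqrt{m_1+m_2}$. The claim follows, since $\varepsilon x-2C\sqrt x$ is increasing for $x\ge n_0$. Modules of dimension below $n_0$ need no cutting. ∎

## 4. Correction over tame algebras

### 4.1. Overview of Section 4

Throughout this section, $\Lambda$ is tame. We prove the following result.

**Theorem 4.1.** *The algebras $\Lambda[t]$ and $\Lambda[t^{\pm1}]$ are rank-stable.*

The main step is a structure theorem over $F=K(t)$.

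**Proposition 4.2.** *For every $\varepsilon>0$, a $\Lambda_F$-object is $\varepsilon$-close, as a $\Lambda[t]$-object, to a finite direct sum of objects $T\otimes_FU$. Here each $T$ is a finite dimensional $\Lambda_F$-module and each $U$ is an $F$-object.*

In Section 4.2 we choose a tile without regard to $t$. In Section 4.3 we split off all summands of the form $T\otimes_FU$. In Section 4.4 we compare $t$ with a generic scalar on the complement. Section 4.5 completes the proofs.

### 4.2. Constant tiles

**Lemma 4.3.** *For a $\Lambda$-object $M$ and $\varepsilon>0$, there is a finite dimensional $\Lambda_K$-module $X$ and a $\Lambda$-linear monomorphism $X\otimes U\to M$ whose cokernel has dimension at most $\varepsilon$.*

*Proof.* The object $M$ is liftable. By Theorems 3.1 and 2.5, it has a subobject of arbitrarily small codimension which is a finite sum of objects of two kinds: $X\otimes U$, and $R\otimes_{k[s]}W$ with $W$ a $K[s]$-object. Decompose each $W$ by Lemma 2.2.

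The object $W_{\rm tor}$ has subobjects $\ker p(s)$ of arbitrarily small codimension. Each primary part of $\ker p(s)$ is liftable over some $k[s']/(s'^j)$. By Jordan form, it is a finite sum of objects $K[s]/(s-\lambda)^{j'}\otimes U$. Tensoring with $R$ gives objects of the first kind.

For $W_{\rm div}$, write $R=R^0\otimes k[s]$, and let $a$ bound the degrees of the matrices by which $\Lambda$ acts. Then
$$X=\Lambda(R^0\otimes Q_m)\subset R^0\otimes Q_{m+a}$$
is a finite dimensional $\Lambda_K$-module. By Lemma 2.4, $W_{\rm div}=Q_{m+a}\otimes U$. Thus $X\otimes U$ embeds in $R\otimes_{k[s]} W_{\rm div}$, with relative codimension at most $a/(m+a)$.

Finally, a finite sum $\bigoplus X_j\otimes U_j$ contains $(\bigoplus X_j^{a_j})\otimes U$, where $|U|=1/q$ and $a_j=\lfloor q|U_j|\rfloor$. The codimension tends to zero as $q\to\infty$. ∎

### 4.3. Summands of finite rank

For an indecomposable finite dimensional $\Lambda_F$-module $T$, let
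$$S_T=\operatorname{Hom}(T,-)/\operatorname{rad}(T,-)$$
be the associated simple coherent functor [ARS]. Call a $\Lambda_F$-object $V$ *residual* if $S_T(V)=0$ for every $T$. A coherent functor that vanishes on all but finitely many indecomposables has finite length, with factors $S_T$. It therefore vanishes on residual objects.

**Lemma 4.4.** *Every $\Lambda_F$-object is a direct sum $V_0\oplus V_1$, where $V_0$ is residual and $V_1$ has direct summands of arbitrarily small codimension that are finite sums of objects $T\otimes_FU$.*

*Proof.* We first show that $S_T(V)\ne0$ implies that $V$ has a nonzero summand $T\otimes_FU$.

Let $J$ be the radical of $\operatorname{End}(T)$. By Tsen's theorem, $D=\operatorname{End}(T)/J$ is a field, finite over $F$. By Lemma 2.4, the $D$-object $S_T(V)$ is isomorphic to $D\otimes_FU$ for some $F$-object $U$. The same lemma lifts $U\to S_T(V)$ to an $F$-linear map $U\to\operatorname{Hom}(T,V)$. We obtain a morphism
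$$\phi:T\otimes_FU\to V$$
for which $S_T(\phi)$ is an isomorphism.

Write $T^*$ for the $F$-dual. For finite dimensional $W$ we have $T^*\otimes_{\Lambda_F}W=\operatorname{Hom}(W,T)^*$. Choose a nonzero $F$-linear functional $\tau$ on $D$. The formula $f\mapsto(g\mapsto\tau(gf))$ embeds $S_T$ in $T^*\otimes_{\Lambda_F}-$. At $W=T$, its image is the annihilator of $J$ in $\operatorname{End}(T)^*$.

The kernel of $T^*\otimes\phi$ is an $\operatorname{End}(T)$-subobject of $\operatorname{End}(T)^*\otimes_FU$. If it were nonzero, it would meet the annihilator of the nilpotent ideal $J$. On this annihilator the map is $S_T(\phi)$, which is injective. Hence $T^*\otimes\phi$ is a monomorphism, and it splits over $F$ by Lemma 2.4.

Now $\Lambda_F$-morphisms $V\to T\otimes_FU$ correspond naturally to $F$-morphisms $T^*\otimes_{\Lambda_F}V\to U$. Extending the morphism that corresponds to the identity of $T\otimes_FU$ gives a retraction of $\phi$.

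To conclude, choose a maximal family of nonzero orthogonal idempotents of $V$ whose images have the form $T\otimes_FU$. Their ranks are summable, so the family is countable and its sum converges to an idempotent. Take its image as $V_1$ and its kernel as $V_0$. Maximality makes $V_0$ residual. ∎

### 4.4. Specialization on residual objects

A finite dimensional $\Lambda_F$-module $Z$ is given by matrices of rational functions in $t$. For all but finitely many $z\in K$, evaluating at $z$ gives a $\Lambda_K$-module $Z(z)$.

**Lemma 4.5.** *If $V$ is residual, then for all but finitely many $z\in K$,*
$$|\operatorname{Hom}_{\Lambda_F}(Z,V)|\le|\operatorname{Hom}_{\Lambda_K}(Z(z),V)| .$$

*Proof.* By Theorem 2.5 over $\overline F$, there is a finite extension $F'/F$ over which $Z$ decomposes into modules of two kinds: modules defined over $K$, and modules $R_\lambda[j]$ with $\lambda\in F'\setminus K$.

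The field $F'$ is the function field of a curve over the $t$-line. For all but finitely many $z$, this decomposition specializes at a point $x$ above $z$ to a decomposition of $Z(z)$.

Put $V'=F'\otimes_FV$. Replacing $(F,V)$ by $(F',V')$ multiplies both sides of the inequality by $[F':F]$, so we may treat the summands separately. For a summand defined over $K$, the two sides agree.

For a summand $R_\lambda[j]$, and any $\mu\in F'$, put
$$h_\mu(j)=|\operatorname{Hom}_{\Lambda_{F'}}(R_\mu[j],V')| .$$
We must show that $h_\lambda(j)\le h_{\lambda(x)}(j)$. By left exactness, $h_\mu$ is subadditive. Hence
$$h_\mu(j)\ge jh,\qquad\text{where}\quad h=\lim_{j\to\infty}h_\mu(j)/j .$$

This limit is independent of $\mu$. Indeed, the companion matrices of $(s-\mu)^j$ and $s^j$ differ by a matrix of rank at most one. The actions of a fixed basis of $\Lambda$ on $R_\mu[j]$ and $R_0[j]$ therefore differ by matrices of rank bounded independently of $j$. Writing Hom as the kernel of $f\mapsto(af-fa)_a$ gives $h_\mu(j)-h_0(j)=O(1)$.

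It remains to prove that $h_\lambda(j)=jh$. Since $\lambda\notin K$, the sequence (2.1) is almost split over $\overline F$. Consider the coherent functor on $\Lambda_F$-modules
$$W\longmapsto\operatorname{coker}\Big(\operatorname{Hom}(R_\lambda[j-1]\oplus R_\lambda[j+1],W_{F'})\to\operatorname{Hom}(R_\lambda[j],W_{F'})\Big).$$
It vanishes on an indecomposable $W$ unless $R_\lambda[j]$ is a summand of $W_{F'}$. In that case, restriction of scalars shows that $W$ is a summand of $R_\lambda[j]$ viewed over $F$. There are only finitely many such $W$.

The functor therefore vanishes on $V$, and
$$h_\lambda(j-1)+h_\lambda(j+1)=2h_\lambda(j)\qquad(j\ge1).$$
As $h_\lambda(0)=0$, the function $h_\lambda$ is linear, as required. ∎

### 4.5. Compatible tilings

*Proof (of Proposition 4.2).* By Lemma 4.4, we may assume that $V$ is residual. Choose $X\otimes U\hookrightarrow V$ by Lemma 4.3, with cokernel of dimension at most $\varepsilon$.

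Put $H=\operatorname{Hom}_{\Lambda_K}(X,V)$. This is an $F$-object, with evaluation map $X_F\otimes_FH\to V$. We claim that for every $F$-subspace $Y\subset X_F$,
$$|H(Y)|\ge|U|\dim_FY.\tag{4.1}$$

If $Y$ is defined over $K$, this follows from the embedding of $X\otimes U$. In general, choose a basis $y_1,\dots,y_r$ of $Y$. Put $y=(y_1,\dots,y_r)\in X_F^r$ and $Z=X_F^r/\Lambda_Fy$. There is an exact sequence
$$0\to\operatorname{Hom}_{\Lambda_F}(Z,V)\to H^r\to H(Y)\to0 .$$
For all but finitely many $z$, the vectors $y_l(z)$ span an $r$-dimensional subspace $Y(z)\subset X$, and $Z(z)=X^r/\Lambda_Ky(z)$. The analogous exact sequence over $K$, together with Lemma 4.5, gives
$$|H(Y)|\ge|H(Y(z))|\ge r|U| .$$
This proves (4.1).

Now let $Y_0$ be a $K$-subspace of $X\otimes Q_m$, and let $Y$ be its $F$-span, of dimension $r$. Projection to a suitable set of $r$ coordinates is injective on $Y$, so $\dim_KY_0\le rm$. Since $H$ is an $F$-object, $H(Y_0)=H(Y)$. Thus
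$$|H(Y_0)|\ge\frac{|U|}{m}\dim_KY_0 .$$

Lemma 2.3 provides a morphism $U'\to H$, with $|U'|=|U|/m$, such that
$$X\otimes Q_m\otimes U'\to V$$
is a monomorphism. This map is $\Lambda$-linear, and its cokernel has dimension at most $\varepsilon$. On $X\otimes Q_{m-1}\otimes U'$, it intertwines multiplication by $t$.

By Lemma 2.4, we can identify $Q_m\otimes U'$ with an $F$-object $U''$, compatibly with multiplication by $t$ on $Q_{m-1}\otimes U'$. Hence $V$ is $(\varepsilon+|V|/m)$-close to $X_F\otimes_FU''$. ∎

One more lemma completes the argument.

**Lemma 4.6.** *Let $A$ be a finitely presented $k$-algebra, $T$ a finite dimensional $A_F$-module, and $U$ an $F$-object. Then $T\otimes_FU$ is approximable over $A[t]$ and over $A[t^{\pm1}]$.*

*Proof.* Choose $z\in K^\times$ that is not a pole of the matrices defining $T$. Write $U=Q_m\otimes U'$, and identify $Q_m$ with $K[t]/(t-z)^m$. This gives a second action of $t$ on $U$, differing from the first by rank at most $|U|/m$.

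A fixed rational function, defined on both operators, takes values on them that differ by rank $O(1/m)$. Thus $T\otimes_FU$ is $O(1/m)$-close to $T_m\otimes U'$, where $T_m$ is a finite dimensional $A_K[t^{\pm1}]$-module. By Łoś's theorem, $T_m$ is an ultraproduct of $A[t^{\pm1}]$-modules. So $T_m\otimes U'$ is liftable. ∎

*Proof (of Theorem 4.1).* Let $V$ be an object over $\Lambda[t]$ or $\Lambda[t^{\pm1}]$, and decompose it by Lemma 2.2. The summand $V_{\rm div}$ is approximable by Proposition 4.2 and Lemma 4.6.

The summand $V_{\rm tor}$ is arbitrarily close to finite sums of objects $\ker(t-\lambda)^j$. Setting $t'=t-\lambda$ makes each of these an object over the finite dimensional algebra $\Lambda[t']/(t'^j)$, hence liftable. Adding back a sequence of scalars representing $\lambda$ lifts the action of $t$. In the Laurent case $\lambda\ne0$, so this lift is invertible. Lemma 2.1 now applies. ∎

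## 5. Obstructions over wild algebras

### 5.1. Overview of Section 5

We prove the converse to Theorem 4.1 in a form that also applies to infinite groups.

**Theorem 5.1.** *Let $A$ be a finitely presented $k$-algebra with a wild finite dimensional quotient. Then neither $A[t]$ nor $A[t^{\pm1}]$ is rank-stable.*

In Section 5.2 we construct the expanding modules. In Section 5.3 we transport them to $A$. Throughout, $n_i=i^2$. For a representation or object $X$ of a Kronecker quiver, we write $X^1\rightrightarrows X^2$ for its source and target spaces.

### 5.2. Expanders with an almost endomorphism

We use the theorem of Bourgain–Yehudayoff [BY]. There are $c_0>0$ and $q$ such that, for every large $i$, the set $[i]=\{0,\dots,i-1\}$ has $q$ strictly increasing partial self-maps $\psi_l$ with
$$\Big|\bigcup_l\psi_l(I)\Big|\ge(1+c_0)|I|\qquad\text{whenever }|I|\le i/2 .$$
After including their inverses, every subset $I$ has at least $c_1\min(|I|,i-|I|)$ images outside $I$, for some fixed $c_1>0$. The passage from such maps to subspaces by leading terms is due to Dvir–Shpilka [DS].

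**Lemma 5.2.** *There are $c>0$, a Kronecker algebra $\Theta$ with finitely many arrows, and a sequence $V$ of $\Theta$-modules with $|V^1|=|V^2|=1$, such that:*

*(a) in $\mathcal C$, the object $V$ has a $\Theta$-linear endomorphism $t$ with $t-\lambda$ invertible for every $\lambda\in K$;*

*(b) every $\Theta$-subobject $X$ satisfies $|X^2|\ge|X^1|$, and $|X^2|\ge\frac12+c$ if $|X^1|=\frac12$.*

*Proof.* At index $i$, give both vertices the basis $[i]\times[i]$, ordered lexicographically. The arrows are the identity and the linear extensions of the partial maps
$$(u,j)\mapsto(\psi_l(u),j),\qquad(u,j)\mapsto(u,j+u),\qquad(u,j)\mapsto(u,j-u).$$
Undefined values are zero. Each of these partial maps is strictly increasing.

Let $t$ send $(u,j)$ to $(u,j+1)$. Its commutator with each arrow has rank at most $2i$, and its eigenspaces have dimension at most $i$. This proves (a). The identity arrow gives the first assertion of (b).

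For the second, let $W$ be a subspace of dimension $i^2/2+o(i^2)$. Let $I$ be the set of leading basis vectors of its nonzero elements, so that $|I|=\dim W$. Let $b$ count the images of elements of $I$ that lie outside $I$. Monotonicity shows that the images of $W$ under all arrows span a space of dimension at least $\dim W+b$.

Apply the expansion of the $\psi_l$ for each fixed $j$. It shows that $I$ differs from a set $[i]\times J$ in at most $b/c_1$ elements.

For $j\in J$ and $j'\notin J$, one of the last two maps sends $(|j-j'|,j)$ to $(|j-j'|,j')$. Each basis vector occurs in at most two of these pairs. Therefore
$$|J|(i-|J|)\le2b+2b/c_1,\qquad\Big|\,|J|-\frac i2\,\Big|\le\frac{b}{c_1i}+o(i).$$
Together these inequalities force $b\ge ci^2$ for large $i$, with $c>0$ depending only on $c_1$. ∎

### 5.3. Transport along a representation embedding

Let $\Lambda$ be a wild quotient of $A$, and take $B$ from Theorem 2.6 for the algebra $\Theta$. Put
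$$\mathsf F=B\otimes_\Theta-,\qquad\mathsf G=\operatorname{Hom}_A(B,-).$$
The module $B$ is finite dimensional, hence finitely presented over $A$. Both functors are therefore defined on objects of $\mathcal C$ over the relevant algebras.

The following observation goes back to Nagase; see [GP, §1].

**Lemma 5.3.** *Every finite dimensional $\Theta$-module $X$ is a direct summand of $\mathsf{GF}X$.*

*Proof.* The unit $X\to\mathsf{GF}X$ becomes a split monomorphism after applying $\mathsf F$. Since $\mathsf F$ is exact and faithful, the unit is injective. Let $X'$ be its cokernel. Then $\mathsf F(\mathsf{GF}X)\cong\mathsf F(X\oplus X')$. By Krull–Schmidt and Theorem 2.6, $\mathsf{GF}X\cong X\oplus X'$. ∎

*Proof (of Theorem 5.1).* Take $V$ from Lemma 5.2, replacing $t$ by $1+t$ in the Laurent case. Suppose that the algebra in question is rank-stable. Then $\mathsf FV$ is liftable.

Applying $\mathsf G$ to a lift gives a sequence $W=(W_i)$ of $\Theta[t]$-modules with $W\cong\mathsf{GF}V$. By Lemma 5.3, there are $\Theta$-linear morphisms
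$$V\xrightarrow{\ \iota\ }W\xrightarrow{\ \pi\ }V,\qquad\pi\iota=1 .$$
By functoriality, every $t-\lambda$ is invertible on $W$. Thus, along $\omega$, all eigenspaces of $t$ on $W_i$ have dimension $o(n_i)$, uniformly in the eigenvalue.

Put $\theta(X)=\dim X^1-(1+c)\dim X^2$, and use the same notation for its normalized limit. The $\Theta$-submodules of $W_i$ that maximize $\theta$ are closed under intersection. Let $N_i$ be the smallest one.

Every nonzero quotient of $N_i$ has $\theta>0$, while every submodule of $\overline W_i=W_i/N_i$ has $\theta\le0$. Hence $\operatorname{Hom}_\Theta(N_i,\overline W_i)=0$, so $N_i$ is stable under $t$.

Since $\Theta$ is finite dimensional, $\Theta$-subobjects of a sequence of modules are represented by submodules. Consequently, quotients of $N$ in $\mathcal C$ have $\theta\ge0$, and subobjects of $\overline W$ have $\theta\le0$. On the other hand, nonzero subobjects of $V$ have $\theta<0$ by Lemma 5.2(b). It follows that $\pi(N)=0$. Therefore $\iota$ induces a monomorphism $V\to\overline W$.

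Factor the characteristic polynomial of $t$ on $\overline W_i$ into linear factors, and let $p_{i,l}$ be the product of the first $l$. The number of Jordan blocks with a given eigenvalue cannot increase on passing to a quotient. So the kernels of $p_{i,l}(t)$ increase from zero to $\overline W_i$ in steps of dimension $o(n_i)$.

We can therefore choose $l=l(i)$ such that the $\Theta$-linear endomorphism $p=(p_{i,l(i)}(t))$ of $\overline W$ satisfies
$$|X^1|=\tfrac12,\qquad\text{where}\quad X=\ker(p\iota)\subset V .$$
Lemma 5.2(b) now gives
$$\theta(V/X)\ge\tfrac12-(1+c)\left(\tfrac12-c\right)>0 .$$
But $p\iota$ embeds $V/X$ in $\overline W$, a contradiction. ∎

Theorems 4.1 and 5.1, together with Drozd's dichotomy, prove Theorem A.

## 6. Applications to groups

### 6.1. Products with finite groups

**Corollary 6.1.** *Let $G$ be finite. Then $G\times\mathbb Z$ is rank-stable over $k$ exactly in the following cases:*

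- *$k$ has characteristic zero;*
- *$k$ has characteristic $p$ and the Sylow $p$-subgroups of $G$ are cyclic, possibly trivial;*
- *$k$ has characteristic two and the Sylow $2$-subgroups of $G$ are dihedral (including the Klein four-group), semidihedral or generalized quaternion.*

*Proof.* These are exactly the cases in which $kG$ is tame, by Bondarenko–Drozd [BD]. Apply Theorem A to $k[G\times\mathbb Z]=kG[t^{\pm1}]$. ∎

For example, $(\mathbb Z/p)^2\times\mathbb Z$ is rank-stable in characteristic $p$ if and only if $p=2$.

### 6.2. Right-angled Artin groups

**Theorem 6.2.** *The group $A_\Gamma$ is rank-stable if and only if every vertex of $\Gamma$ has degree at most one.*

*Proof.* Suppose that some vertex has two neighbours. Then $A_\Gamma$ retracts onto $F_2\times\mathbb Z$ or $\mathbb Z^2\times\mathbb Z$. Stability passes to retracts: pull an object back along the retraction, lift it, and restrict.

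Both $k[F_2]$ and $k[\mathbb Z^2]$ surject onto $k[x,y]/(x^2,xy^2,y^3)$, by sending the generators to $1+x$ and $1+y$. This algebra is wild [Dr1]. Theorem 5.1 therefore shows that $A_\Gamma$ is unstable.

Otherwise, $A_\Gamma$ is a free product of copies of $\mathbb Z$ and $\mathbb Z^2$. Lifts over the free factors can be padded with trivial representations to a common dimension and then combined. The group $\mathbb Z$ is stable by Theorem A with $\Lambda=k$. It remains to treat an object $V$ over $k[x^{\pm1},t^{\pm1}]$.

Decompose $V$ by Lemma 2.2. Each $\ker(t-\lambda)^j$ is an object over $\Lambda[x^{\pm1}]$, where $\Lambda=k[t']/(t'^j)$ and $t'=t-\lambda$. This $\Lambda$ is tame, so Theorem 4.1 shows that $V_{\rm tor}$ is approximable.

Regard $V_{\rm div}$ as an object over the tame Kronecker algebra with two arrows, acting by $1$ and $x$. By Proposition 4.2, it is $\varepsilon$-close to a finite sum of objects $T\otimes_FU$, where
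$$T=(\alpha,\beta:T^1\rightrightarrows T^2).$$
The kernels and cokernels of the maps $\alpha\otimes U$ and $\beta\otimes U$ have total dimension $O(\varepsilon)$.

For each $T$, shrink the larger of $T^1,T^2$ until their dimensions agree. Then change $\alpha$ and $\beta$ by matrices of rank equal to their coranks, making both invertible. The total cost is $O(\varepsilon)$.

Thus $V_{\rm div}$ is $O(\varepsilon)$-close to a finite sum of objects $T^1\otimes_FU$, with $x$ acting by $\alpha^{-1}\beta$. These are approximable by Lemma 4.6 for $A=k[x^{\pm1}]$. Lemma 2.1 completes the proof. ∎

## References

[AP] G. Arzhantseva and L. Păunescu, *Linear sofic groups and algebras*, Trans. Amer. Math. Soc. 369 (2017).

[ARS] M. Auslander, I. Reiten and S. Smalø, *Representation Theory of Artin Algebras*, Cambridge University Press, 1995.

[Ba] B. Bachner, *Linear sofic representations of amenable algebras*, arXiv:2602.05039.

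[BBG] T. Bauer, G. Blachar and B. Greenfeld, *Rank-stability of polynomial equations*, arXiv:2401.04676.

[Be] G. Belitskii, *Normal forms in matrix spaces*, Integral Equations Operator Theory 38 (2000).

[BD] V. Bondarenko and Yu. Drozd, *The representation type of finite groups*, Zap. Nauchn. Sem. LOMI 71 (1977).

[BY] J. Bourgain and A. Yehudayoff, *Expansion in $SL_2(\mathbb R)$ and monotone expanders*, Geom. Funct. Anal. 23 (2013).

[CB1] W. Crawley-Boevey, *On tame algebras and bocses*, Proc. London Math. Soc. 56 (1988).

[CB2] W. Crawley-Boevey, *Tame algebras and generic modules*, Proc. London Math. Soc. 63 (1991).

[Dr1] Yu. Drozd, *Representations of commutative algebras*, Funct. Anal. Appl. 6 (1972).

[Dr2] Yu. Drozd, *Tame and wild matrix problems*, Lecture Notes in Math. 832, Springer, 1980.

[DS] Z. Dvir and A. Shpilka, *Towards dimension expanders over finite fields*, Combinatorica 31 (2011).

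[Ec] S. Eckert, *Tame hereditary path algebras and amenability*, arXiv:1808.02092; *Wild Kronecker quivers and amenability*, arXiv:2011.02040; *Tame (hereditary) algebras of amenable representation type*, arXiv:2012.08461; *Clannish algebras are of amenable representation type*, arXiv:2208.08838.

[El] G. Elek, *Infinite dimensional representations of finite dimensional algebras and amenability*, Math. Ann. 369 (2017).

[EG] G. Elek and Ł. Grabowski, *Almost commuting matrices with respect to the rank metric*, Groups Geom. Dyn. 15 (2021).

[FR] M. Fortin and C. Reutenauer, *Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank*, Sém. Lothar. Combin. 52 (2004).

[GP] L. Gregory and M. Prest, *Representation embeddings, interpretation functors and controlled wild algebras*, arXiv:1411.3221.

[Io] A. Ioana, *Stability for product groups and property $(\tau)$*, J. Funct. Anal. 279 (2020).

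[IKQS] G. Ivanyos, M. Karpinski, Y. Qiao and M. Santha, *Generalized Wong sequences and their applications to Edmonds' problems*, J. Comput. System Sci. 81 (2015).

[LT] R. Lipton and R. Tarjan, *Applications of a planar separator theorem*, SIAM J. Comput. 9 (1980).

[Se] V. Sergeichuk, *Canonical matrices for linear matrix problems*, Linear Algebra Appl. 317 (2000).

[XZ] Y. Xu and Y. Zhang, *Indecomposability and the number of links*, Sci. China Ser. A 44 (2001).
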